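\documentclass{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\oB}{\overline{B}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{Universal central extension and homology of the group of\\ exact volume-preserving homeomorphisms}
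\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the universal central extension of the group of exact volume-preserving homeomorphisms of a closed manifold $M$ of dimension $n\geq 6$. It is a topological form of the Lichnerowicz extension, and it is universal among all central extensions, with no continuity assumption. More generally, we express the integral homology of the discrete group of volume-preserving homeomorphisms, in all degrees up to $n/2-1$, in terms of the topological group $\Homeo(M)$ and the real chains on $M$. The main step is a volume-preserving version of Mather's acyclicity theorem in this range of degrees.
\end{abstract}

\tableofcontents

\section{Introduction}

The group $\Homeo(M,\mu)$ of volume-preserving homeomorphisms of a closed connected smooth $n$-manifold $M$ is a classical transformation group, studied since the work of Oxtoby and Ulam \cite{OU}. In this article we describe its homology as an abstract group in degrees up to $n/2-1$, and we use this to classify all central extensions of its subgroup of exact homeomorphisms.

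The model for our results is infinitesimal. The Lie algebra of exact divergence-free vector fields is perfect, and it has a central extension by $H^{n-2}_{\mathrm{dR}}(M)\cong H_2(M,\R)$ that goes back to Lichnerowicz \cite{Li} and Ismagilov \cite{Is}. Roger \cite{Ro} conjectured that this extension is universal among continuous ones. Janssens, Ryvkin and Vizman \cite{JRV} proved the conjecture, and for $n=3$ they obtained a universal central extension in the category of Lie groups.

Much less is known about the underlying abstract groups. Exact volume-preserving diffeomorphisms form a simple group by a theorem of Thurston (see \cite{Ba}). McDuff \cite{McD} related the higher homology to a Haefliger classifying space, and the case of degree two is raised as a question in \cite{Na2}. For homeomorphisms, Fathi \cite{Fa} settled degree one in dimension $n\geq 3$. In higher degrees there are non-vanishing results, see for instance \cite{Br}, but to our knowledge the second homology had not been computed even for a ball. If the volume is dropped, the answer is known in all degrees: the compactly supported homeomorphisms of $\R^n$ form an acyclic group by Mather \cite{Ma}, and $\Homeo(M)$ has the same homology as a discrete and as a topological group by Thurston \cite{Th}.

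Recall that an isotopy $g_t$ from the identity to a volume-preserving homeomorphism has a \emph{mass flow} in $H_1(M,\R)$, obtained by integrating the trajectories $t\mapsto g_t(x)$ over $x\in M$. The homotopy classes of isotopies with zero mass flow form a group $\widetilde{\Homeo}_{\ex}(M,\mu)$. Their endpoints form the group $\Homeo_{\ex}(M,\mu)$ of \emph{exact} volume-preserving homeomorphisms, which is Fathi's simple group. We prove that for $n\geq 6$ there is a central extension
\begin{equation}\label{eq:uce}
H_2(M,\R)\longrightarrow \widehat{\Homeo}_{\ex}(M,\mu)\longrightarrow \widetilde{\Homeo}_{\ex}(M,\mu)
\end{equation}
whose middle term is the universal central extension of $\Homeo_{\ex}(M,\mu)$ in the category of all groups.

This is the degree two case of our main result. Integrating simplices instead of paths gives a \emph{higher mass flow}
\begin{equation}\label{eq:main}
\theta\colon \oB(M)\longrightarrow \prod_{i\geq 1}K\big(H_i(M,\R),i\big).
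\end{equation}
Here $\oB(M)$ is the homotopy fibre of the map from the classifying space of the discrete group $\Homeo(M,\mu)$ to that of the topological group $\Homeo(M)$. Our main result is that for $n\geq 6$, the homotopy fibre of $\theta$ has trivial reduced integral homology in degrees $j\leq n/2-1$. For a ball this says that
\begin{equation}\label{eq:ball}
H_j\big(\Homeo_c(\R^n,\mathrm{vol}),\Z\big)=0\qquad\text{for } 1\leq j\leq n/2-1 .
\end{equation}

Mather's proof places infinitely many conjugates of a cycle next to each other. In a ball of finite volume there is no room for this, and cutting the cycle into small pieces does not reduce its total volume. We get around this difficulty by first treating the homeomorphisms as measurable transformations. Up to errors of small measure these can be modelled on a Cantor set, where independent coordinates provide the room that disjoint supports do not. What remains is a cycle that fixes a Cantor set of almost full measure, and a general position argument moves it into a ball of small volume. Both steps come with uniform bounds on the length of the chains involved, so they can be repeated infinitely often.

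The restriction on the degree comes from general position. Some restriction on the dimension is necessary, since for $n=2$ the group in \eqref{eq:ball} is not perfect \cite{CHS}. We do not settle the second homology for $3\leq n\leq 5$, and our method does not apply to diffeomorphisms.

The article is organised as follows.
\begin{itemize}
\item In Section~\ref{s:prelim} we introduce the group $G$ of volume-preserving homeomorphisms of a cube, and its countable power $G^{\N}$.
\item In Section~\ref{s:meas} we show that $G^{\N}$ becomes acyclic after dividing out the sequences that move a set of vanishing measure.
\item In Section~\ref{s:cantor} we study the homeomorphisms that fix a Cantor set.
\item In Section~\ref{s:local} we combine these results to prove \eqref{eq:ball}.
\item In Section~\ref{s:global} we pass from the cube to arbitrary compact manifolds.
\item In Section~\ref{s:uce} we construct the extension \eqref{eq:uce} and prove that it is universal.
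\end{itemize}
Appendix~\ref{app:hom} contains three lemmas on group homology, and Appendix~\ref{app:gp} contains the general position arguments.

\section{\texorpdfstring{The group $G$ and its powers}{The group G and its powers}}\label{s:prelim}

Throughout, $n\geq 6$. Groups are discrete and homology has integer coefficients unless stated otherwise. We write $D=[0,1]^n$ and denote Lebesgue measure by $\lambda$.

\subsection{Good measures and cubes}

A finite Borel measure on a manifold is \emph{good} if it has no atoms, is positive on nonempty open sets, and vanishes on the boundary.

\begin{Theorem}[\cite{OU,BE,Fa}]\label{thm:OU}
Let $\mu,\nu$ be good measures of the same mass on a connected $\sigma$-compact $n$-manifold $V$. Then $h_*\mu=\nu$ for a homeomorphism $h$ that fixes $\partial V$ pointwise and fixes every end of $V$. If $V$ is compact, $h$ can be chosen isotopic to the identity relative to $\partial V$.
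\end{Theorem}

For a bounded open set $U\subset\R^n$, let $G(U)$ be the group of compactly supported $\lambda$-preserving homeomorphisms of $U$, and put $G=G(\intr D)$. By Theorem~\ref{thm:OU}, $G(U)\cong G$ whenever $U$ is homeomorphic to $\R^n$.

\begin{Definition}
A \emph{cube of volume $a$} in $U$ is an orientation-preserving embedding $\varphi$ of a neighbourhood of $D$ into $U$ that multiplies $\lambda$ by $a$. The induced homomorphism $G\to G(U)$ is also denoted by $\varphi$. For $a<1$, we write $s_a$ for the concentric Euclidean cube of volume $a$ in $\intr D$.
\end{Definition}

If $U\cong\R^n$, then every cycle of $G(U)$ comes from a cube in $U$. Moreover, $U$ contains disjoint cubes of any finitely many prescribed volumes with sum less than $\lambda(U)$.

\begin{Lemma}\label{lem:move}
Two finite families of disjoint cubes with the same volumes in a connected open set $U$ differ by an element of $G(U)$.
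\end{Lemma}
\begin{proof}
By the stable homeomorphism theorem \cite{Ki} they differ by a compactly supported homeomorphism. Take a compact connected $n$-dimensional PL submanifold that contains its support and all the cubes in its interior. Correct the measure by Theorem~\ref{thm:OU} on the complement of the first family in this submanifold.
\end{proof}

We call a Cantor set $K\subset\intr D$ \emph{tame} if it is the intersection of a decreasing sequence of neighbourhoods, each a finite disjoint union of rectangular boxes. This holds if $K\subset E^n$ for a Cantor set $E\subset(0,1)$. It is classical that every homeomorphism between tame Cantor sets extends to a compactly supported homeomorphism of $\intr D$, see \cite{DV}. We denote by $G_K\subset G$ the pointwise stabiliser of $K$. The ends of $D\setminus K$ are the points of $K$. By Theorem~\ref{thm:OU}, the groups $G_K$ for tame $K$ are therefore all isomorphic, through homeomorphisms of the complements that multiply $\lambda$ by a constant.

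\subsection{Bounded families of cycles}

The \emph{length} of a chain in the normalised bar complex is the sum of the absolute values of its coefficients. A family of chains is \emph{bounded} if its lengths are bounded. We will prove \eqref{eq:ball} by induction, with the hypothesis
\begin{equation*}\tag{$A_k$}
H_j(G^{\N})=0\quad\text{for }0<j<k .
\end{equation*}
It implies the same vanishing for $G^I$ for every countable set $I$. By the K\"unneth formula it also gives $H_k(G^{I\sqcup J})=H_k(G^I)\oplus H_k(G^J)$.

\begin{Lemma}\label{lem:bounded}
Assume $(A_k)$, and let $I$ be countable.
\begin{enumerate}
\item Taking components identifies $H_k(G^I)$ with the group of bounded families $(z_i)_{i\in I}$ of $k$-cycles of $G$, modulo boundaries of bounded families.
\item There is a constant $\ell_0$ such that every $k$-cycle of $G$ of length $r$ is a sum of $r$ cycles of length at most $\ell_0$.
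\item There is a constant $\ell_1\geq\ell_0$, independent of $I$, such that every family of $k$-cycles of length at most $\ell_0$ is the family of components of a cycle of $G^I$ of length at most $\ell_1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Write chains as signed lists of simplices. The \emph{type} of a list records the signs, the coincidences among the simplices and their faces, and the entries of these that equal $1$. Lists of bounded length have only finitely many types. A family of cycles of one type defines a cycle of the same length in the corresponding power of $G$. Summing over the types lifts any bounded family of cycles, in any degree. This proves surjectivity in 1., and 3.\ follows once $\ell_0$ is chosen.

Suppose that the components of a cycle $z$ of $G^I$ are $\partial w_i$, with $(w_i)$ bounded. Partition $I$ according to the joint type of $(z_i,w_i)$. On each of the finitely many parts $z$ is a boundary, so $[z]=0$ by the K\"unneth formula.

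For $0<j<k$, the $j$-cycles of a given length bound chains of uniformly bounded length. Otherwise a sequence of counterexamples would lift to a nonzero class in $H_j(G^{\N})$. Starting from $h_0=0$, we can thus choose linear maps $h_j$ for $0<j<k$, uniformly bounded on simplices, with $\partial h_j\sigma=\sigma-h_{j-1}\partial\sigma$. A $k$-cycle $\sum\pm\sigma$ is then the sum of the cycles $\pm(\sigma-h_{k-1}\partial\sigma)$, which proves 2.
\end{proof}

We will use the following notation. Let $\Gamma$ be $G$ or $G_K$. In the second case, all sets in this paragraph are disjoint from $K$. A countable family of subsets of $\intr D$ is \emph{null} if the diameters tend to zero and the family does not accumulate at $\partial D$. A null family of disjoint cubes $\varphi_e$ defines a homomorphism $\prod_eG\to\Gamma$. Suppose that we have such a family $(\varphi_{i,e})_e$ for every $i\in\N$, together with a bounded family of $k$-cycles $(z_{i,e})_{i,e}$. Under $(A_k)$ these define a class
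\[
\textstyle\sum_e\varphi_ez_e\in H_k(\Gamma^{\N}).
\]
We suppress the index $i$, and all constructions are carried out for each $i$ separately. These sums obey two rules.
\begin{itemize}
\item[(S1)] The sum depends only on the class of the family $(z_e)$, and it is additive under finite partitions of the index set.
\item[(S2)] Suppose that the cubes are distributed over a null family of connected open sets $U_a$, finitely many to each, and that the $U_a$ fall into two subfamilies of pairwise disjoint sets. Then the sum does not change if the cubes in each $U_a$ are replaced by other cubes in $U_a$ of the same volumes, all cubes being disjoint again.
\end{itemize}
For (S2), treat the two subfamilies separately by (S1). For each of them, the two homomorphisms are conjugate by Lemma~\ref{lem:move}.

\section{The quotient by small supports is acyclic}\label{s:meas}

Let $\Lambda$ be a group of measure-preserving transformations of a probability space. We denote by $\cN(\Lambda)$ the normal subgroup of sequences $(g_i)\in\Lambda^{\N}$ for which the measure of $\{x\,;\,g_ix\neq x\}$ tends to zero. In this section we show that $G^{\N}/\cN(G)$ is acyclic. This quotient does not see the topology of $D$, so we can compute it on a Cantor space.

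\subsection{Triangular homeomorphisms of a Cantor space}

Order the pairs of integers $(j,l)$ with $1\leq l\leq j$ lexicographically. We call $j$ the \emph{level} of $(j,l)$. Define finite groups $R_{j,l}$ recursively: if $N-1$ is the product of the orders of all preceding groups, then $R_{j,l}$ is the quotient of the free group $F_l$ by the intersection of its subgroups of index at most $N$. Let
\[
X=\prod_{(j,l)}R_{j,l}
\]
with its Haar probability measure, and let $A$ be the group of measure-preserving homeomorphisms of $X$. A \emph{$j$-cylinder} is a subset obtained by prescribing all coordinates of level at most $j$.

Every positive integer divides the order of almost every $R_{j,l}$. So clopen sets have rational measure, and can be divided into clopen sets in any rational proportions. By a back-and-forth argument, any two nonempty clopen sets are related by a homeomorphism that multiplies the measure by a constant.

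For $0\leq m<j$, let $A_{j,m}$ be the group of all $g\in A$ with the following two properties:
\begin{itemize}
\item the coordinates of $gx$ that precede $(j,m+1)$ depend only on the corresponding coordinates of $x$;
\item $(gx)_{j,l}=x_{j,l}$ for $l>m$.
\end{itemize}
For $m\geq j$ put $A_{j,m}=A$. Then $A_{j,m}\subset A_{j,m+1}$.

Let $I$ be countable. We call $S\subset I\times\N$ \emph{large} if each slice $S_i=\{j\,;\,(i,j)\in S\}$ is infinite. For large $S$ we set
\[
T_m=\{(g_i)\in A^I\,;\,g_i\in A_{j,m}\text{ for all }(i,j)\in S\},\qquad \Gamma_S=\bigcup_mT_m .
\]

\begin{Lemma}\label{lem:triangular}
The group $\Gamma_S$ is acyclic.
\end{Lemma}
\begin{proof}
Call $\Pi\subset A^I$ a \emph{translation group} if, for some $m_0$, its elements act by left translations on the coordinates $(j,l)$ with $l\leq m_0$ and fix the other coordinates. Let $T^\Pi$ be the centraliser of $\Pi$ in $\Gamma_S$. We prove by induction on $q\geq1$ that $H_q(T^\Pi)=0$ for all translation groups $\Pi$.

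A class in $H_q(T^\Pi)$ comes from a finite ordered simplicial complex $Z$ with a cocycle $\alpha$, that is, with elements $\alpha_{vw}\in T^\Pi$ on the edges such that $\alpha_{uv}\alpha_{vw}=\alpha_{uw}$ on triangles. Choose $m\geq m_0$ such that $\alpha$ takes values in $T_m$ and $Z$ has at most $m+1$ vertices. Assign distinct free generators $\xi_v$ of $F_{m+1}$ to the vertices. Let $\psi_v\in T^\Pi$ be the element whose $i$-th component is left translation by $\xi_v$ on all coordinates $(j,m+1)$ with $j\in S_i$ and $j>m$. Put
\[
\beta_{vw}=\psi_v^{-1}\alpha_{vw}\psi_w,\qquad \gamma_{vw}=\psi_v^{-1}\psi_w .
\]
Then $\alpha$ and $\beta$ induce the same map on $H_q(Z)$, and $\gamma$ induces zero. The centraliser in $T^\Pi$ of the values of $\gamma$ on a simplex is $T^{\Pi'}$ for another translation group $\Pi'$. By Lemma~\ref{lem:conj} and the induction hypothesis, it suffices to show that on each simplex $(v_0,\dots,v_p)$ the cocycles $\beta$ and $\gamma$ are conjugate in $T^\Pi$.

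The construction of the conjugating element is a finite, nonlinear form of Fell's absorption principle. We work in one factor $i\in I$, and consider only levels $j\in S_i$ with $j>m$. The elements $\xi_{v_0}^{-1}\xi_{v_a}$ for $1\leq a\leq p$ are a basis of a free factor $F$ of $F_{m+1}$. Sending them to $\beta_{v_0v_a}$, or to $\gamma_{v_0v_a}$, gives two actions of $F$ on $X$. Both commute with $\Pi$.

Let $X'_j$ be the product of the groups that precede $R_j:=R_{j,m+1}$, and let $X_j=X_j'\times R_j$. Both actions descend to product actions on $X_j$, given on $R_j$ by left translation. Since $F$ is a retract of $F_{m+1}$, the definition of $R_j$ shows that the kernel of $F\to R_j$ acts trivially on $X_j'$, for both actions.

We construct $\Pi$-equivariant bijections $h_j$ of $X_j$ that preserve the coordinate $R_j$ and carry the $\gamma$-action to the $\beta$-action. Let $j^-$ be the level before $j$ among those considered. Choose representatives $r$ for the $F$-orbits in $R_j$. On each slice $X_j'\times\{r\}$ put $h_j=h_{j^-}\times\id$, or $h_j=\id$ if $j$ is the first level. The stabiliser of $r$ acts trivially on the slice, so $h_j$ extends uniquely to an intertwining bijection of $X_j$. It commutes with $\Pi$ because it does so on the slices.

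The projection $X_j\to X_{j^-}\times\prod_{l>m+1}R_{j^-,l}$ is equivariant for both actions, with $F$ acting trivially on the last factor. The map $h_j$ covers the intertwiner $h_{j^-}\times\id$ on the slices, and hence everywhere. So the $h_j$ define an element of $A$ that lies in $A_{j,m+1}$ for all $j\in S_i$. Doing this for all $i$ gives the required element of $T_{m+1}\cap T^\Pi$.
\end{proof}

\begin{Proposition}\label{prop:cantorgroup}
Let $I$ be countable, let $K_i\subset X$ be closed for $i\in I$, and let $A_{K_i}\subset A$ be the pointwise stabilisers. Then $\prod_{i\in I}A_{K_i}$ is acyclic.
\end{Proposition}
\begin{proof}
We apply Lemma~\ref{lem:sparse} twice. Its gluing condition can be checked in each factor $i$ separately. Given finitely many pairs $(g_a,S_a)$, we choose levels $j_1<j_2<\cdots$ with $j_r\in S_{a(r)}$, where $a(r)$ runs cyclically through the indices. We then put $S_a'=\{j_r\,;\,a(r)=a\}$.

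First consider $A^I$ with the subgroups $\Gamma_S$ of Lemma~\ref{lem:triangular}. We construct maps $f_r=g_{a(r)}\pi_r$, where $\pi_r$ permutes the $(j_r-1)$-cylinders and leaves all later coordinates unchanged. Take $\pi_1=\id$. If $j_{r+1}$ is large enough, then $g_{a(r+1)}^{-1}f_r$ maps each $j_r$-cylinder to a union of $(j_{r+1}-1)$-cylinders. Since it preserves the measure, we can choose $\pi_{r+1}$ so that every $j_r$-cylinder has the same image under $f_{r+1}$ and $f_r$. The diameters of these images tend to zero, so the $f_r$ converge to some $g\in A$. It satisfies $g_{a(r)}^{-1}g\in A_{j_r,0}$ for all $r$. This is the gluing condition, so $A^I$ is acyclic.

For $\prod_iA_{K_i}$, let $\Gamma_S$ instead consist of those $(g_i)$ for which $g_i$ preserves each $j$-cylinder that meets $K_i$, for all $j\in S_i$. This is a countable product of groups of measure-preserving homeomorphisms of clopen sets. It is therefore a power of $A$, and acyclic. To glue, take $j_{r+1}$ so large that $g_{a(r+1)}(Q')\subset g_{a(r)}(Q)$ whenever $Q'\subset Q$ are a $j_{r+1}$-cylinder and a $j_r$-cylinder that meet $K_i$. The clopen sets $Q\setminus\bigcup Q'$ and $g_{a(r)}(Q)\setminus\bigcup g_{a(r+1)}(Q')$ have the same measure. Choose measure-preserving homeomorphisms between them, use $g_{a(1)}$ on the $j_1$-cylinders that miss $K_i$, and use the identity on $K_i$. The result is an element $g\in A_{K_i}$ with $g(Q)=g_{a(r)}(Q)$ for all such $Q$, as required.
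\end{proof}

\subsection{Approximation in measure}

Let $\Aut$ be the group of measure-preserving automorphisms of a standard atomless probability space. It is complete for the \emph{uniform metric}, given by the measure of the set where two automorphisms differ. For $G$, the following lemma is a form of a theorem of White \cite{Wh}.

\begin{Lemma}\label{lem:lusin}
The groups $A\subset\Aut(X)$ and $G\subset\Aut(D,\lambda)$ are dense for the uniform metric.
\end{Lemma}
\begin{proof}
Suppose that $f\in\Aut(X)$ maps the atoms of a clopen partition $\mathcal P$ to those of a clopen partition $\mathcal P'$, modulo null sets. Refine $\mathcal P$ to a clopen partition of small mesh. Its image refines $\mathcal P'$ and has rational masses, so it can be approximated by a clopen refinement of $\mathcal P'$ with the same masses. After a change on a set of arbitrarily small measure, $f$ maps the one refinement to the other. Start with the trivial partitions and repeat this alternately for $f$ and $f^{-1}$, with changes of small total measure. The limit induces an automorphism of the algebra of clopen sets, so it lies in $A$.

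Now let $f\in\Aut(D,\lambda)$, and let $E\subset(0,1)$ be a Cantor set of measure close to $1$. By Lusin's theorem, $f$ is a continuous injection on a Cantor set $K\subset E^n\cap f^{-1}(E^n)$ of measure close to $1$. Both $K$ and $f(K)$ are tame. So $f|_K$ extends to a homeomorphism supported in a Euclidean cube $D'\subset\intr D$ with $K\subset\intr D'$. Correct the measure on $D'\setminus K$ by Theorem~\ref{thm:OU}.
\end{proof}

\begin{Proposition}\label{prop:quotient}
The group $G^{\N}/\cN(G)$ is acyclic.
\end{Proposition}
\begin{proof}
By Lemma~\ref{lem:lusin}, $G^{\N}/\cN(G)\cong\Aut^{\N}/\cN(\Aut)\cong A^{\N}/\cN(A)$. Every finite subset of $\cN(A)$ lies in a subgroup $\prod_iA_{K_i}\subset\cN(A)$, where $K_i$ is the common fixed set of the $i$-th components. So both $\cN(A)$ and $A^{\N}$ are acyclic by Proposition~\ref{prop:cantorgroup}, and hence so is their quotient.
\end{proof}

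\section{Homeomorphisms that fix a Cantor set}\label{s:cantor}

In this section we fix $k\geq1$ with $2k+2\leq n$ and assume $(A_k)$. We show that fixing a tame Cantor set creates no new homology in degrees up to $k$.

\subsection{Trees and cones}\label{ss:model}

Since the groups $G_K$ are all isomorphic, we may take $K$ to lie on a line parallel to a coordinate axis. Put $W=D\setminus K$. Let $\cT$ be the infinite binary tree with a root of valence one, and let $J=[-1,1]^{n-2}$. Draw $\cT$ in a plane, running from $\partial D$ towards $K$, and thicken it in the other $n-2$ directions by an amount that tends to zero. This gives a proper PL embedding $\iota\colon\cT\times J\to W$ with $\iota^{-1}(\partial D)=\{\text{root}\}\times J$, and a box $B_e\subset\intr D$ for each edge $e$, with the following properties.
\begin{itemize}
\item The boxes are strictly nested or disjoint according to the order of $\cT$. Their diameters tend to zero, and they shrink down to $K$.
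\item If $\cT_e$ is the part of $\cT$ beyond the midpoint $m_e$ of $e$, then $\iota^{-1}(B_e)=\cT_e\times J$ and $\iota^{-1}(\partial B_e)=\{m_e\}\times J$.
\end{itemize}
Let $\Sigma_j\subset W$ be the union of the spheres $\partial B_e$ for the edges $e$ of level $j$.

Fix a sequence of distinct points on the moment curve in $\intr J$. By a \emph{complex} we mean a finite simplicial complex $P$ of dimension at most $k-1$ with vertices in this sequence. We allow the empty complex, of dimension $-1$. Any $2k$ of the vertices are affinely independent, so complexes are embedded in $J$. We set
\[
L(P)=\partial D\cup\iota(\cT\times P),\qquad
\Gamma(P)=\{g\in G_K\,;\,g=\id\text{ on a neighbourhood of $L(P)$ in }W\}.
\]
In particular $\Gamma(\emptyset)=G_K$. For a large set $S\subset\N\times\N$, let $\Gamma_S(P)\subset\Gamma(P)^{\N}$ consist of the sequences $(g_i)$ for which $g_i$ is the identity near $\Sigma_j$ whenever $j\in S_i$.

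\begin{Lemma}\label{lem:cone}
Let $P$ be a cone. Then $H_j(\Gamma(P)^{\N})=0$ for $0<j<k$, and $H_k(\Gamma(P)^{\N})$ is generated by the images of the groups $H_k(\Gamma_S(P))$.
\end{Lemma}
\begin{proof}
An infinite set of levels cuts $W$ into regions $R$. Each is the interior of one ball with finitely many smaller balls removed. Put $O=R\setminus L(P)$ and $Z=S^n\setminus O$, where $S^n=\R^n\cup\{\infty\}$. Then $Z$ is the product of a finite tree with $P$, with PL balls attached along copies of the cone $P$ in their boundaries. So $Z$ is collapsible, its regular neighbourhoods are balls, and $O\cong\R^n$. It follows that $\Gamma_S(P)=\prod G(O)$ is a countable power of $G$. By $(A_k)$ and Lemma~\ref{lem:sparse}, it remains to check the gluing condition.

Choose levels $j_r\in S_{a(r)}$ cyclically, as in Proposition~\ref{prop:cantorgroup}. Since the $g_a$ fix $K$, we can arrange that $g_{a(r+1)}(B_c)\subset\intr g_{a(r)}(B_e)$ whenever $B_c\subset B_e$ have levels $j_{r+1}$ and $j_r$. Extend the $g_a$ to $S^n$ by the identity. For a region $R$ between these two levels, consider the map given by $g_{a(r)}$ near $S^n\setminus\intr B_e$, by $g_{a(r+1)}$ near the balls $B_c$, and by the identity near $L(P)\cap\overline R$. It is a local homeomorphism that is injective on $Z$, so it embeds a neighbourhood of $Z$.

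By the Schoenflies theorem \cite{Bro}, its restriction to a small ball around $Z$ extends to a homeomorphism of $S^n$. The complementary ball and its image lie in $D$ and have equal volumes, so Theorem~\ref{thm:OU} makes the extension preserve $\lambda$. Use this extension on $R$, and use $g_{a(1)}$ on the outermost region. These maps fit together to an element $g\in\Gamma(P)$ that agrees with $g_{a(r)}$ near $\Sigma_{j_r}$ for every $r$.
\end{proof}

\begin{Lemma}\label{lem:coning}
Let $1\leq j\leq k$ and $\dim P\leq k-j-1$. Then $H_j(\Gamma(P)^{\N})$ is generated by the images of the groups $H_j(\Gamma(v*P)^{\N})$, where $v$ is a vertex outside $P$. In particular, it vanishes if $j<k$.
\end{Lemma}
\begin{proof}
For a finite set $F$ of vertices outside $P$, let $F*P$ be the union of the cones $v*P$ with $v\in F$. Consider the semi-simplicial set $Y$ whose $p$-simplices are the pairs $(F,\,g\,\Gamma(F*P)^{\N})$, with $|F|=p+1$ and $g\in\Gamma(P)^{\N}$. A simplex is determined by its vertices, and $Y/\Gamma(P)^{\N}$ is an infinite simplex.

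We claim that $Y$ is contractible. Take finitely many simplices, represented by $(F_a,g_a)$, and a vertex $v$ later than all vertices of $P$ and of the $F_a$. We work in each factor separately. By Lemmas~\ref{lem:extend} and~\ref{lem:disjoint}, there is a $g\in\Gamma(P)$ such that $gL(v*P)$ meets each $g_aL(F_a*P)$ exactly in $L(P)$. The germs of $g$ along $L(v*P)$ and of $g_a$ along $L(F_a*P)$ then combine to the germ of an embedding. By Lemma~\ref{lem:extend}, this germ extends to an element of $\Gamma(P)$. So the vertex $(v,g)$ is a cone point for the given simplices, which proves the claim.

Now use induction on $j$. For $0<p<j$, the stabiliser of a $p$-simplex is conjugate to $\Gamma(F*P)^{\N}$, and $\dim(F*P)\leq k-j\leq k-(j-p)-1$. So its homology vanishes in degree $j-p$, and Lemma~\ref{lem:stab} applies. The last statement follows from Lemma~\ref{lem:cone}.
\end{proof}

\subsection{Moving cycles into a ball}

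\begin{Proposition}\label{prop:GK}
We have $H_j(G_K^{\N})=0$ for $0<j<k$. The group $H_k(G_K^{\N})$ is generated by classes $(\varphi_iy_i)_{i\in\N}$, where each $\varphi_i$ is a single cube in $\intr D\setminus K$ and $(y_i)$ is a bounded family of cycles of $G$.
\end{Proposition}
\begin{proof}
The first statement is Lemma~\ref{lem:coning} for $P=\emptyset$. For the second, Lemmas~\ref{lem:coning} and~\ref{lem:cone} reduce us to a cycle $z$ of $\Gamma_S(P)$, where $P$ is a point.

Call the root and the edges with level in $S$ \emph{nodes}, and put $B_{\mathrm{root}}=D$. The nodes form a tree, with the root in generation $0$. Let $O_e\cong\R^n$ be the region between $\partial B_e$ and the balls $B_c$ of the children $c$ of $e$, with $L(P)$ removed. Shrinking $S$ enlarges $\Gamma_S(P)$, and $\lambda(K)=0$. So we may assume that $\sum_c\lambda(B_c)<\lambda(O_e)$ for all nodes $e$. We can then choose disjoint embeddings $\varphi_c$ of neighbourhoods of the balls $B_c$ into $O_e$ that preserve $\lambda$ and the orientation.

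Let $z_e$ and $y_e$ be the restrictions of $z$ to $O_e$ and to $B_e$. These are bounded families of cycles, each carried by a cube, and the class of $z$ in $H_k(G_K^{\N})$ is $\sum_ez_e$. Since $B_e$ contains $O_e$ and the $B_c$ as disjoint subsets, (S1) gives
\[
\sum_{e\neq\mathrm{root}}\varphi_ey_e=\sum_{e\neq\mathrm{root}}\varphi_ez_e+\sum_{e\neq\mathrm{root}}\ \sum_{c\text{ child of }e}\varphi_ey_c .
\]
For a node $a$, let $U_a$ be the interior of $B_a$ with the balls of its grandchildren removed. These connected sets are disjoint for nodes whose generations have the same parity. If $e$ is a child of $a$, then $U_a$ contains $O_a$ and $O_e$. By (S2), we may therefore replace $\varphi_ez_e$ by $z_e$, and $\varphi_ey_c$ by $\varphi_cy_c$. The last sum then cancels the terms of generation at least $2$ on the left, and we obtain
\[
\sum_ez_e=z_{\mathrm{root}}+\sum_{e\text{ of generation }1}\varphi_ey_e .
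\]
The right-hand side comes from the groups $G(O_{\mathrm{root}})$, so it is carried by one cube for each $i$.
\end{proof}

\section{Local triviality}\label{s:local}

We can now reduce the volume of a cycle without increasing its length. Put $\delta=10^{-n}$.

\begin{Proposition}\label{prop:shrink}
Let $2k+2\leq n$, assume $(A_k)$, and let $\ell_1$ be as in Lemma~\ref{lem:bounded}. There is a constant $c$ such that every $k$-cycle $z$ of $G$ of length at most $\ell_1$ can be written as
\[
z=s_\delta z'+\partial w,
\]
where $z'$ is a cycle of length at most $\ell_1$ and $w$ has length at most $c$.
\end{Proposition}
\begin{proof}
Suppose not, and let $z_i$ be a counterexample for $c=i$.

Every finite subset of $\cN(G)$ lies in a subgroup $\prod_iG_{K_i}$, where the $K_i$ are tame Cantor sets of positive measure with $a_i:=\lambda(D\setminus K_i)\to0$. Indeed, intersect the common fixed sets with sets $E_i^n$ of large measure, and pass to the perfect kernels. By Proposition~\ref{prop:GK}, we get $H_j(\cN(G))=0$ for $0<j<k$. Proposition~\ref{prop:quotient} and the Hochschild--Serre spectral sequence now show that $H_k(\cN(G))\to H_k(G^{\N})$ is surjective.

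So the class of $(z_i)$ comes from one of the groups $\prod_iG_{K_i}$. Cubes in $D\setminus K_i$ have volume less than $a_i$. By Proposition~\ref{prop:GK} and Lemma~\ref{lem:move}, the class of $(z_i)$ therefore equals that of $(s_{a_i}y_i)$ for a bounded family $(y_i)$. By Lemma~\ref{lem:bounded}, $y_i=y_{i,1}+\dots+y_{i,r}$ for cycles $y_{i,b}$ of length at most $\ell_0$, with $r$ independent of $i$.

Discard the finitely many $i$ with $ra_i\geq\delta$. For the others, choose $r$ disjoint cubes of volume $a_i$ inside the cube $s_\delta$. They define a homomorphism $G^r\to G$ that factors through $s_\delta$. Apply it to a cycle of $G^r$ of length at most $\ell_1$ with components $y_{i,b}$. The result is $s_\delta z_i'$ for a cycle $z_i'$ of length at most $\ell_1$. By (S1) and Lemma~\ref{lem:move}, the families $(z_i)$ and $(s_\delta z_i')$ have the same class. By Lemma~\ref{lem:bounded} they differ by the boundary of a bounded family. For large $i$ this contradicts the choice of $z_i$.
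\end{proof}

The last step is Mather's infinite repetition \cite{Ma}, with decreasing volumes as in Fathi's proof of perfectness \cite{Fa}.

\begin{Theorem}\label{thm:local}
Let $n\geq6$ and $1\leq k\leq n/2-1$. Then $H_k(G^I)=0$ for every countable set $I$. In particular, the group of compactly supported volume-preserving homeomorphisms of $\R^n$ has trivial homology in these degrees.
\end{Theorem}
\begin{proof}
By induction we may assume $(A_k)$. By Lemma~\ref{lem:bounded}, $H_k(G^{\N})$ is generated by families $z_0$ of cycles of length at most $\ell_1$. Applying Proposition~\ref{prop:shrink} repeatedly, we find $z_1,z_2,\dots$ of length at most $\ell_1$ with $z_m=s_\delta z_{m+1}+\partial w_m$, where all $w_m$ have length at most $c$.

For $m\geq1$, choose disjoint Euclidean cubes $\varphi_m$ of side $10^{-m}$, lined up along a segment in $\intr D$ and converging to a point. Choose a null family of connected open sets $U_m$ containing $\varphi_m$ and $\varphi_{m+1}$, with $U_m\cap U_{m'}=\emptyset$ for $|m-m'|\geq2$. The cubes $\varphi_ms_\delta$ and $\varphi_{m+1}$ have the same volume. So (S1) and (S2) give
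\[
\sum_{m\geq1}\varphi_mz_m=\sum_{m\geq1}\varphi_ms_\delta z_{m+1}=\sum_{m\geq2}\varphi_mz_m .
\]
Hence $\varphi_1z_1=0$ in $H_k(G^{\N})$. The classes of $z_0$, $s_\delta z_1$ and $\varphi_1z_1$ agree, so $H_k(G^{\N})=0$. The statement for $\R^n$ follows because that group is an increasing union of copies of $G$.
\end{proof}

\section{The higher mass flow}\label{s:global}

In this section $N$ is a compact connected smooth $n$-manifold, possibly with boundary and corners, and $\mu$ is a smooth positive density. We put $k=\lfloor n/2\rfloor-1$.

\subsection{Flat bundles and measure chains}

Let $\cG(N)$ be the simplicial group whose $p$-simplices are the continuous families $g\colon\Delta^p\to\Homeo(N)$ that are the identity on a common neighbourhood of $\partial N$. Its $\mu$-preserving vertices form a discrete group $G(N,\mu)$. We define
\[
\oB(N)=\cG(N)/G(N,\mu),
\]
which is the homotopy fibre of $BG(N,\mu)\to B\cG(N)$.

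By Theorem~\ref{thm:OU}, $\oB(N)$ is connected, and its simplices can be described as classes $[g,\nu]$. Here $g$ is a simplex of $\cG(N)$, and $\nu$ is a good measure of mass $\mu(N)$ that equals $\mu$ near $\partial N$. The identifications are $[gh,\nu]=[g,h_*\nu]$ for vertices $h$ of $\cG(N)$.

For a manifold $V$, let $\cR(V)$ be the simplicial vector space whose $p$-simplices are the compactly supported finite signed Borel measures on $C^0(\Delta^p,V)$. These are Thurston's measure chains. The inclusion of the real singular chains induces natural isomorphisms $H_i(V,\R)\cong\pi_i\cR(V)$ \cite{Ha,Za}. So the component $\cR_0(V)$ of zero is weakly equivalent to $\prod_{i\geq1}K(H_i(V,\R),i)$. We regard a measure on $V$ as a measure on the constant simplices.

\begin{Definition}
The \emph{higher mass flow} is the simplicial map
\[
\theta\colon\oB(N)\to\cR_0(\intr N),\qquad \theta[g,\nu]=\big(x\mapsto g(\,\cdot\,)x\big)_*\nu-\mu .
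\]
\end{Definition}

The two terms cancel near $\partial N$. We call a map \emph{$k$-acyclic} if its homotopy fibres are nonempty and have trivial reduced homology in degrees at most $k$. Equivalently, its relative homology vanishes in degrees at most $k+1$ for all local coefficient systems on the target. This property is preserved by finite products and by homotopy colimits.

\subsection{Cutting along a hypersurface}

Let $C\times(0,1)\subset N$ be a collar of a compact connected hypersurface $C$ with $\partial C=C\cap\partial N$, and write $C_t=C\times\{t\}$. For a finite nonempty set $S\subset(0,1)$, let $C_S=\bigcup_{t\in S}C_t$. Let $\oB_S\subset\oB(N)$ consist of the simplices $[g,\nu]$ with $g=\id$ and $\nu=\mu$ near $C_S$. Normalising $g$ to be the identity at one vertex shows that $\oB_S=\bigcap_{t\in S}\oB_t$.

Resolutions by such cuts are familiar from Mather--Thurston theory, cf.\ \cite{Se,McD,Na1}. The next lemma is a form of Thurston's fragmentation.

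\begin{Lemma}\label{lem:frag}
The map $\operatorname{hocolim}_S\oB_S\simeq\bigcup_t\oB_t\to\oB(N)$ is a weak equivalence.
\end{Lemma}
\begin{proof}
Consider a simplicial map from a finite simplicial pair $(Z,Z_0)$ of dimension $d$ to $(\oB(N),\bigcup_t\oB_t)$. Simplices of $\oB(N)$ and of $\oB_t$ can be restricted along affine maps, so we may subdivide $Z$ freely. The image of $Z_0$ lies in finitely many $\oB_t$. Choose new values $t_0,\dots,t_d$, and closed collars $V_i'\subset\intr V_i$ of $C_{t_i}$, such that the $V_i$ are disjoint from each other and from these finitely many $C_t$.

Pass to the barycentric subdivision of a fine triangulation. Colour its vertices by $0,\dots,d$, so that open stars of the same colour are disjoint. On the star of a vertex $v$, our map is $z\mapsto[g_v(z),\nu_v]$ for a continuous family with $g_v(v)=\id$. We may assume that all $g_v(z)$ are as close to the identity as we like.

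Let $v$ have colour $i$. By the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK}, there is a continuous family $\tilde g_v(z)$ supported in $V_i$ that agrees with $g_v(z)$ on $V_i'$, with $\tilde g_v(v)=\id$. By Theorem~\ref{thm:OU}, there is a homeomorphism $\phi_v$, isotopic to the identity with support in $V_i'$, such that $(\phi_v^{-1})_*\nu_v=\mu$ near $C_{t_i}$. All these maps can be taken to be the identity near $\partial N$.

The family $\tilde g_v(z)\phi_v$ is null-homotopic with support in $V_i$. Shrink the stars slightly, so that their interiors still cover $Z$. Use the null-homotopy to extend the family from the shrunken star to a null-homotopic family $u_v$ on $Z$ that is the identity outside the star of $v$. Let $u=\prod_vu_v$. At each $z\in Z$, the nontrivial factors have disjoint supports.

Our map is homotopic to the one given on the stars by $z\mapsto[u(z)^{-1}g_v(z),\nu_v]$. The homotopy is supported in $\bigcup V_i$, so it keeps $Z_0$ in $\bigcup_t\oB_t$. On the shrunken star of $v$ the new map equals $[u^{-1}g_v\phi_v,(\phi_v^{-1})_*\nu_v]$, which lies in $\oB_{t_i}$. After one more subdivision, all of $Z$ maps into $\bigcup_t\oB_t$.
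\end{proof}

Let $Y_S$ be the union of those components of $\cR(\intr N\setminus C_S)$ whose vertices $r$ have total mass zero and are such that $\mu+r$ gives positive mass to every component of $N\setminus C_S$.

\begin{Lemma}\label{lem:join}
The map $\operatorname{hocolim}_SY_S\to\cR_0(\intr N)$ is a weak equivalence.
\end{Lemma}
\begin{proof}
Let $F_S$ be the homotopy fibre of $\cR(\intr N\setminus C_S)\to\cR(\intr N)$ over zero. By excision, $\pi_iF_S=\bigoplus_{t\in S}H_i(C,\R)$, and $F_S\to\prod_{t\in S}F_t$ is a weak equivalence. So $\operatorname{hocolim}_SF_S$ is the join of the spaces $F_t$.

A vertex of $F_t$ is a $1$-chain whose boundary $r$ avoids $C_t$. Its component is determined by the mass $b\in\R$ that it transports across $C_t$ in the positive direction. Label this component by $a_t=\mu(C\times(0,t))-b$. For $s<t$, the slab between $C_s$ and $C_t$ then has mass $a_t-a_s$ for $\mu+r$. The homotopy fibre of the map in the lemma is therefore the part $F$ of the join on which $a_t$ increases strictly with $t$, and on which the following holds:
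\begin{itemize}
\item if $C$ separates $N$, all $a_t$ lie in a fixed open interval;
\item if $C$ does not separate $N$, any two of the $a_t$ differ by less than $\mu(N)$.
\end{itemize}
For a nonempty open interval $U$, let $F(U)$ be the part of the join on which the $a_t$ increase strictly and lie in $U$. It is weakly contractible, because a finite subcomplex is coned off by any vertex with larger $t$ and larger label in $U$. This settles the first case. In the second case, $F$ is the union of the $F(U)$ over intervals of length at most $\mu(N)$, and $F(U)\cap F(U')=F(U\cap U')$. By the nerve theorem, $F\simeq\R$.
\end{proof}

\subsection{Global triviality}

\begin{Theorem}\label{thm:global}
Let $N$ be a compact connected smooth manifold of dimension $n\geq6$. Then the homotopy fibre of $\theta\colon\oB(N)\to\cR_0(\intr N)$ has trivial reduced homology in degrees $j\leq n/2-1$.
\end{Theorem}
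\begin{proof}
If $N$ is a ball, then $\cR_0(\intr N)$ is contractible, and so is $\cG(N)$ by the Alexander trick. So $\oB(N)\simeq BG$, and the statement is Theorem~\ref{thm:local}.

Suppose that the statement holds, for all densities, for $C\times[0,1]$ and for the components of $N$ cut along $C$. The components of $\oB_S$ and of $Y_S$ are both indexed by the ways of distributing the mass $\mu(N)$, in positive amounts, over the pieces of $N$ cut along $C_S$. On each component, $\theta\colon\oB_S\to Y_S$ is a translate of the product of the higher mass flows of these pieces, taken for smooth densities that equal $\mu$ near $C_S\cup\partial N$. So it is $k$-acyclic. By Lemmas~\ref{lem:frag} and~\ref{lem:join}, the statement holds for $N$.

Now use induction, first on the largest index $d$ in a handle decomposition of $N$, and then on the number of handles. Let $N$ be obtained from $N'$ by attaching a handle of index $d$. If $d=1$, let $C$ be the cocore of the handle, so that $C\times[0,1]$ is a ball. If $d\geq2$, let $C\cong S^{d-1}\times D^{n-d}$ be the attaching region. Cutting along $C$ gives $N'$ and a ball, and $C\times[0,1]$ has handles of index at most $d-1$. In both cases the previous paragraph applies.
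\end{proof}

Let $M$ be closed and connected. Then $\cG(M)$ is the singular complex of the topological group $\Homeo(M)$. It acts on the affine space $\mu+\cR_0(M)$, and $\mu+\theta$ is equivariant. Let $E(M)$ be the homotopy quotient of this action. It sits in a fibration
\[
\prod_{i\geq1}K\big(H_i(M,\R),i\big)\longrightarrow E(M)\longrightarrow B\cG(M).
\]

\begin{Corollary}\label{cor:homology}
For $n\geq6$ and $j\leq n/2-1$, the discrete group $\Homeo(M,\mu)$ satisfies
\[
H_j\big(\Homeo(M,\mu),\Z\big)\cong H_j\big(E(M),\Z\big),\qquad
H_j\big(\Homeo(M,\mu),\Z/p\big)\cong H_j\big(B\cG(M),\Z/p\big)
\]
for every prime $p$.
\end{Corollary}
\begin{proof}
The homotopy quotient of $\oB(M)$ by $\cG(M)$ is $B\Homeo(M,\mu)$, and passing to homotopy quotients does not change the homotopy fibre of $\theta$. Eilenberg--MacLane spaces of real vector spaces have the mod $p$ homology of a point.
\end{proof}

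\section{Universal central extensions}\label{s:uce}

Let $M$ be closed and connected. The group $\pi_1\oB(M)$ consists of the homotopy classes of isotopies from the identity to elements of $\Homeo(M,\mu)$, and $\pi_1(\theta)$ is the mass flow. Its kernel is $\widetilde{\Homeo}_{\ex}(M,\mu)$. By \cite{Fa}, one obtains the same groups if only volume-preserving isotopies are allowed, but we will not need this. Let $F$ be the homotopy fibre of $\theta$, and define
\[
\widehat{\Homeo}_{\ex}(M,\mu):=\pi_1F .
\]
An element of this group is represented by an isotopy together with a real $2$-chain that bounds its integrated trajectory.

\begin{Theorem}\label{thm:uce}
Let $M$ be a closed connected smooth manifold of dimension $n\geq6$. Then $\widehat{\Homeo}_{\ex}(M,\mu)$ is a central extension of $\widetilde{\Homeo}_{\ex}(M,\mu)$ by $H_2(M,\R)$. It is the universal central extension of the abstract groups $\widetilde{\Homeo}_{\ex}(M,\mu)$ and $\Homeo_{\ex}(M,\mu)$. In particular, there is an exact sequence
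\[
0\to H_2(M,\R)\to H_2\big(\Homeo_{\ex}(M,\mu),\Z\big)\to\pi_1\Homeo(M)\to H_1(M,\R),
\]
in which the last map is the mass flow.
\end{Theorem}
\begin{proof}
We have $\pi_2\oB(M)=\pi_2\Homeo(M)$, and we first show that $\pi_2(\theta)=0$. The argument is due to Gottlieb \cite{Go}. A based sphere of homeomorphisms gives a map $f\colon S^2\times M\to M$, and $\theta$ sends its class to $\mu(M)\,f_*[S^2\times\{x\}]$. For $c\in H^2(M,\R)$ write $f^*c=1\times c+b\,u\times1$, where $u$ generates $H^2(S^2,\R)$. Let $m$ be minimal with $c^m=0$. Then $0=f^*c^m=mb\,u\times c^{m-1}$, so $b=0$.

The homotopy sequence of $\theta$ now gives the central extension \eqref{eq:uce}. The space $F$ is also the homotopy fibre of $B\Homeo(M,\mu)\to E(M)$. So the homomorphism $\pi_1F\to\Homeo(M,\mu)$, whose image is $\Homeo_{\ex}(M,\mu)$, has central kernel as well.

By Theorem~\ref{thm:global}, $H_1(F)=H_2(F)=0$, and hence $H_1(\pi_1F)=H_2(\pi_1F)=0$. A central extension whose total group has trivial first and second homology is universal, and its kernel is the second homology of the quotient \cite[\S5]{Mi}. Finally, the kernel of $\widetilde{\Homeo}_{\ex}(M,\mu)\to\Homeo_{\ex}(M,\mu)$ consists of the loops with zero mass flow, which gives the exact sequence.
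\end{proof}

\begin{Remark}
Let $g\colon\Delta^2\to\mathrm{Diff}(M,\mu)$ be smooth, with velocity fields $X_s$ and $X_t$, and let $\sigma$ be a closed $2$-form. Then
\[
\langle\sigma,\theta[g,\mu]\rangle=\int_{\Delta^2}\Big(\int_M\sigma(X_s,X_t)\,\mu\Big)\,ds\,dt .
\]
The inner integral is the Lichnerowicz cocycle of $\sigma$. So the extension \eqref{eq:uce} is built from the same cocycles as the universal central extension of the Lie algebra in \cite{JRV}.
\end{Remark}

\appendix

\section{Three lemmas on group homology}\label{app:hom}

If a group $\Gamma$ acts on a semi-simplicial set $Y$, there is a spectral sequence
\begin{equation}\label{eq:ss}
E^1_{p,q}=\bigoplus_{\sigma\in Y_p/\Gamma}H_q(\Gamma_\sigma)\ \Longrightarrow\ H_{p+q}(Y_{h\Gamma}),
\end{equation}
where $Y_{h\Gamma}$ is the homotopy quotient. Its bottom row is the chain complex of $Y/\Gamma$. The first lemma is an immediate consequence.

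\begin{Lemma}\label{lem:stab}
Let $j\geq1$, and let $Y$ and $Y/\Gamma$ be contractible. Suppose that $H_{j-p}(\Gamma_\sigma)=0$ for all $p$-simplices $\sigma$ with $0<p<j$. Then $H_j(\Gamma)$ is generated by the images of the $j$-th homology groups of the vertex stabilisers.
\end{Lemma}

The poset in the next proof is modelled on the flag arguments of de la Harpe and McDuff \cite{HM}. Recall that $S\subset I\times\N$ is large if all its slices are infinite.

\begin{Lemma}\label{lem:sparse}
Suppose that subgroups $\Gamma_S\subset\Gamma$ are given for all large $S$, with $\Gamma_{S\cup S'}=\Gamma_S\cap\Gamma_{S'}$. Assume the following \emph{gluing condition}: for finitely many $g_a\in\Gamma$ and large sets $S_a$, there are large sets $S_a'\subset S_a$ and an element $g\in\bigcap_ag_a\Gamma_{S_a'}$.

Let $j\geq 1$. If $H_q(\Gamma_S)=0$ for all $S$ and $0<q<j$, then $H_j(\Gamma)$ is generated by the images of the groups $H_j(\Gamma_S)$.
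\end{Lemma}
\begin{proof}
Order the pairs $(S,g\Gamma_S)$ by declaring $(S,g\Gamma_S)\leq(S',g\Gamma_{S'})$ for $S\subset S'$, and let $Y$ be the complex of chains in this poset. All stabilisers are conjugate to groups $\Gamma_S$. The quotient $Y/\Gamma$ is the complex of chains of large sets, which is contractible because there is a greatest one. By Lemma~\ref{lem:stab}, it remains to show that $Y$ is contractible.

Take finitely many elements $x_a=(S_a,g_a\Gamma_{S_a})$, and choose $S_a'$ and $g$ by the gluing condition. Let $U_a$ be the union of the $S_b'$ with $x_b\leq x_a$. For such $b$ we have $g_a\in g_b\Gamma_{S_b}\subset g\Gamma_{S_b'}$, so $g_a\in g\Gamma_{U_a}$. The map $f(x_a)=(U_a,g\Gamma_{U_a})$ is therefore order-preserving, and
\[
x_a\geq f(x_a)\leq(I\times\N,\,g\Gamma_{I\times\N}).
\]
So the inclusion of every finite subposet is null-homotopic.
\end{proof}

\begin{Lemma}\label{lem:conj}
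Let $q\geq 1$, and let $\beta,\gamma\colon Z\to B\Gamma$ be given by cocycles on an ordered simplicial complex $Z$. Suppose that for each simplex $\sigma$, the restrictions $\beta|_\sigma$ and $\gamma|_\sigma$ are conjugate by an element of $\Gamma$. Suppose also that the centraliser of the values of $\gamma|_\sigma$ has trivial homology in degrees $1,\dots,q-1$. Then $\beta_*=\gamma_*$ on $H_q(Z)$.
\end{Lemma}
\begin{proof}
Let $Y$ consist of the pairs $(\sigma,\eta)$, where $\eta$ is a cocycle on $\sigma$ conjugate to $\gamma|_\sigma$. The group $\Gamma$ acts on $Y$ by conjugation, with quotient $Z$, and the stabilisers are conjugate to the centralisers in the statement. Both $\beta$ and $\gamma$ define sections of $Y\to Z$. By \eqref{eq:ss}, the two resulting images in $H_q(Y_{h\Gamma})$ of a class in $H_q(Z)$ differ by classes from the vertex stabilisers.

The map $(\sigma,\eta)\mapsto\eta$ induces a map $Y_{h\Gamma}\to(B\Gamma)_{h\Gamma}\simeq B(\Gamma\rtimes\Gamma)$. Consider the homomorphisms $m(a,b)=ab$ and $p(a,b)=b$ from $\Gamma\rtimes\Gamma$ to $\Gamma$. They agree on $1\rtimes\Gamma$, so $m_*-p_*$ kills the classes from the vertex stabilisers. Composed with the two sections, $m_*-p_*$ gives $\beta_*$ and $\gamma_*$.
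\end{proof}

\section{General position in the complement of a Cantor set}\label{app:gp}

We use the notation of Section~\ref{ss:model}. Away from $\partial D$, the polyhedra $L(P)$ have dimension at most $k$, and $2k+2\leq n$. For complexes $P\subset P'$, the space $L(P')$ deformation retracts to $L(P)$, because $\cT$ contracts to its root.

A homeomorphism of $W$ is \emph{small} if it moves points by less than a prescribed positive continuous function, which we always take to tend to zero at $K$. We use two classical results.
\begin{itemize}
\item \emph{Smoothing} \cite[Essay I, Theorem 4.1 and Essay IV, Theorem 10.1]{KS}. Let $e\colon\Omega\to W$ be an open topological embedding of an open set $\Omega\subset W$. Suppose that $e$ is smooth near a closed subset $U\supset\partial D$ onto which $\Omega$ deformation retracts. Then $e$ is isotopic to a smooth embedding, by an arbitrarily small isotopy that is constant near $U$. Hence $ce$ is a smooth embedding for a small homeomorphism $c$ of $W$ that is the identity near $U$.
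\item \emph{Immersions} (Smale, Hirsch, Gromov; see \cite{EM}). Immersions of a neighbourhood of a polyhedron of positive codimension satisfy the relative, parametric and $C^0$-dense $h$-principle. In our situation, a formal immersion is a map to $W$ together with a map to $\mathrm{GL}_n(\R)$.
\end{itemize}

Let $P\subset P'$. An \emph{admissible germ} is the germ along $L(P')$ of an open embedding $e$ into $W$, such that $e=\id$ near $L(P)$ and $e(x)-x\to0$ as $x\to K$.

\begin{Lemma}\label{lem:extend}
Every admissible germ $e$ that preserves $\lambda$ is the germ of an element of $\Gamma(P)$.
\end{Lemma}
\begin{proof}
We first extend $e$ to a homeomorphism of $D$ that fixes $K$, ignoring the measure. For this we may assume that $e$ is smooth, by smoothing relative to a regular neighbourhood of $L(P)$.

\paragraph{Step 1: a formal homotopy.} Let $H_t$ be the straight-line homotopy from the inclusion of $L(P')$ to $e$. Since $K$ lies on a line and $k+2<n$, a small perturbation makes $H_t$ avoid $K$. We have $H_t(x)-x\to0$ as $x\to K$, so $H$ is a proper homotopy in $W$. The deformation retraction of $L(P')$ to $L(P)$ gives a homotopy $\Phi_t$ of maps to $\mathrm{GL}_n(\R)$, from the identity matrix to the derivative of $e$. Both homotopies can be taken constant near $L(P)$.

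\paragraph{Step 2: two regular homotopies.} Choose $\chi\colon W\to[0,1]$ that is alternately $0$ and $1$ on long ranges of levels, with long transitions in between. Let $Q_0$ and $Q_1$ be the unions of slightly smaller closed ranges on which $\chi=0$ and $\chi=1$. Since $H$ is proper, we can arrange that $Q_0\cap e(L(P')\cap Q_1)=\emptyset$. We can also arrange that each of these ranges contains a level $j$ such that only points of that range have $H$-tracks that meet $\Sigma_j$.

The formal immersion $(H_\chi,\Phi_\chi)$ is holonomic near $Q_0\cup Q_1\cup L(P)$. By the $h$-principle, it is homotopic relative to a neighbourhood of this set to an immersion $e'$. By the parametric $h$-principle, there is a regular homotopy from the inclusion to $e'$ that is constant near $Q_0\cup L(P)$. Likewise there is one from $e'$ to $e$ that is constant near $Q_1\cup L(P)$. By $C^0$-density, both can be kept close to the tracks of $H$. So both are proper, and in each of them the tracks of the moving points avoid $\Sigma_j$ for infinitely many $j$.

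\paragraph{Step 3: ambient isotopies.} Since $2k+1<n$, general position makes first $e'$, and then both regular homotopies, injective on $L(P')$ at all times. No double point has both preimages in the set where the map is prescribed, so this can be done relative to that set. A local homeomorphism that is proper and injective on a closed set embeds a neighbourhood of it. So both homotopies are now isotopies of a neighbourhood of $L(P')$.

Cut off their velocity fields outside thin neighbourhoods of their tracks. Each resulting time-dependent vector field vanishes near $L(P)$ and near infinitely many $\Sigma_j$. Its flow is therefore complete and preserves the balls bounded by these $\Sigma_j$, so it extends to $D$ by the identity on $K$. The composite of the two flows is a homeomorphism $f$ with germ $e$.

\paragraph{Step 4: the measure.} Return to the original germ $e$ and its extension $f$. Choose a closed regular neighbourhood $U$ of $L(P')$ in $W$ near which $f$ preserves $\lambda$. The manifold $V=W\setminus\intr U$ is connected, and $\lambda$ and $f^{-1}_*\lambda$ are good measures of equal mass on it. By Theorem~\ref{thm:OU}, $c_*\lambda=f^{-1}_*\lambda$ for a homeomorphism $c$ of $V$ that fixes the boundary and the ends. Each end of $V$ converges to a point of $K$, so $c$ extends to $D$ by the identity. Then $fc\in\Gamma(P)$ has germ $e$.
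\end{proof}

\begin{Lemma}\label{lem:disjoint}
Let $P_a\supset P$ be finitely many complexes, let $g_a\in\Gamma(P)$, and let $v$ be a vertex outside all $P_a$. Suppose that $\dim P\leq k-2$. Then there is a $\lambda$-preserving admissible germ $e$ along $L(v*P)$ with
\[
eL(v*P)\cap g_aL(P_a)=L(P)\quad\text{for all }a.
\]
\end{Lemma}
\begin{proof}
Choose a closed regular neighbourhood $U$ of $L(P)$, compatible with all the polyhedra involved, near which all $g_a$ are the identity. Let $L'=L(v*P)\setminus\intr U$. We first find a small homeomorphism $f$, equal to the identity near $U$, such that $f(L')$ avoids all $g_aL(P_a)$.

Suppose that $f$ works for the indices before $a$. By smoothing, $cf^{-1}g_a$ is a smooth embedding near $L(P_a)$ for a small homeomorphism $c$. Since $2k<n$, a small diffeomorphism $u$ moves $L'$ off $cf^{-1}g_aL(P_a)$. Near $U$ these sets are already disjoint, so both $c$ and $u$ can be taken to be the identity there. Then $fc^{-1}u$ works for $a$. It still works for the earlier indices if $c$ and $u$ are small enough, because all the sets are closed in $W$.

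Put $\nu=f^{-1}_*\lambda$. Choose a regular neighbourhood $V$ of the connected polyhedron $L'$ in $W\setminus\intr U$, such that $f(V)$ avoids all $g_aL(P_a)$ and $\nu(\partial V)=0$. Since $\lambda(L')=0$, there is a good measure $\nu'$ on $V$ of mass $\nu(V)$ that equals $\lambda$ near $L'$. By Theorem~\ref{thm:OU}, $h_*\nu'=\nu$ for a homeomorphism $h$ of $V$ that fixes the boundary and the ends. Extend $h$ by the identity. The germ of $fh$ along $L(v*P)$ has the required properties.
\end{proof}

\end{document}
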